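# Quantized relaxation rates for nonlinear Schrödinger equations with many bound states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic nonlinear Schrödinger equation in $\mathbb R^3$ with a potential supporting any finite number of bound states. The nonlinear Fermi golden rule is assumed, at whatever order the resonances occur. We determine the rate at which each small localized solution approaches its limiting standing wave. Either the distance is $O(t^{-3/2})$, or it is bounded above and below by multiples of $t^{-1/(2(p-1))}$, where $p$ belongs to a finite list of integers read off from the eigenvalues. Every entry of the list is realized, on excited branches as well as on the ground state branch. The proof rests on master equations for the individual mode powers and on a dichotomy for their solutions which tolerates errors that are nonlocal in time.

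## 1. Introduction and statement of main results

We study the large time behavior of
$$i\partial_tu=Hu+\lambda|u|^2u,\qquad H=-\Delta+V,\quad x\in\mathbb R^3,\quad \lambda\in\mathbb R\setminus\{0\}.\tag{1.1}$$
The $L^2$ norm and the energy $\mathbf H[u]=\frac12\langle Hu,u\rangle+\frac\lambda4\int|u|^4$ are conserved. Consequently, small $H^1$ data give global solutions which stay small in $H^1$.

Soffer and Weinstein [SW2] treated two bound states with $2E_1>E_0$. They showed that a small localized solution approaches a single nonlinear bound state plus radiation, with $O(t^{-1/2})$ remainders and a logarithmic phase correction. They anticipated analogous results for more bound states. Cuccagna and Maeda [CM1, CM2] proved convergence for any number of bound states, without a rate. Here we find the rates.

**(H1)** $V$ is a real Schwartz function, and zero is neither an eigenvalue nor a resonance of $H$. The eigenvalues $E_0<\dots<E_n<0$, $n\ge1$, are simple, with real normalized eigenfunctions $\psi_l$.

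For $m\in\mathbb Z^{n+1}$ put $\omega_m=\sum m_lE_l$, $|m|=(|m_0|,\dots,|m_n|)$ and $\|m\|=\sum|m_l|$. Let $e_l$ be the unit vectors.

**(H2)** $\omega_m\ne0$ whenever $m\neq0$ and $\sum m_l\in\{0,1\}$.

Let $\mathcal M=\{m:\sum m_l=1\}$. An index $m\in\mathcal M$ is *resonant* if $\omega_m>0$. Let $\mathcal R$ be the set of resonant $m$ for which $|m|$ is minimal in the componentwise order. It is finite by Dickson's lemma. Following [CM2], set $\psi_{e_l}=\psi_l$, and for $\|m\|\ge3$ define recursively
$$G_m=\lambda\sum\psi_a\psi_b\psi_c,\qquad \psi_m=-(H-\omega_m)^{-1}G_m\quad\text{if }\omega_m<0 .$$
The sum runs over nonresonant $a,b,c\in\mathcal M$ with $a-b+c=m$ and $|a|+|b|+|c|=|m|$.

**(H3)** (Fermi golden rule) $\Gamma_m:=\pi\langle G_m,\delta(H-\omega_m)G_m\rangle>0$ for all $m\in\mathcal R$.

From each $E_j$ there bifurcates a branch of real bound states [RW]:
$$H\Psi_{j,\rho}+\lambda\Psi_{j,\rho}^3=E_{j,\rho}\Psi_{j,\rho},\qquad \int\Psi_{j,\rho}\psi_j=\rho\ge0 .$$
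For $j<l$ we define the *order of resonance*
$$N_{jl}=\min\{N\in\mathbb N:\ E_j+N(E_l-E_j)>0\}\ \ge2 .$$
Finally, let $X=L^4+L^\infty$, and let $\Pi_c=1-\Pi_d$ be the continuous spectral projection of $H$.

**Theorem 1.1.** *Assume (H1)–(H3). There is $\epsilon_0>0$ with the following property. Let $u(0)\in H^1\cap L^1$ and $\|u(0)\|_{H^1}\le\epsilon_0$. Then there are $j\in\{0,\dots,n\}$, $\rho\ge0$, a real phase $\gamma(t)$, a function $\eta_+\in\Pi_cL^2$, and an integer*
$$p\in\{1\}\cup\{N_{jl}:\ j<l\le n\},\qquad p=1\ \text{ if }\rho=0,$$
*called the type of $u$, such that $\Xi(t)=u(t)-e^{-i\gamma(t)}\Psi_{j,\rho}$ satisfies the following for large $t$.*

*(1) If $p\ge2$, then*
$$\|\Xi(t)\|_X+\|\Xi(t)-e^{-itH}\eta_+\|_2\le K\,t^{-\frac1{2(p-1)}},$$
$$\inf_{\vartheta\in\mathbb R}\big\|\langle x\rangle^{-2}\big(u(t)-e^{i\vartheta}\Psi_{j,\rho}\big)\big\|_2\ge K^{-1}t^{-\frac1{2(p-1)}} .$$
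*Moreover, $\gamma(t)-E_{j,\rho}t$ is $O(\log t)$ if $p=2$, and $O(t^{1-\frac1{p-1}})$ if $p\geq3$.*

*(2) If $p=1$, then*
$$\|\Xi(t)\|_X\le Kt^{-3/2},\qquad\|\Xi(t)-e^{-itH}\eta_+\|_2\le Kt^{-1},$$
*and $\gamma(t)-E_{j,\rho}t$ has a limit.*

*The constant $K$ depends on the solution.*

**Theorem 1.2.** *Assume (H1)–(H3), and let $j<l$. There are data, arbitrarily small in $H^1\cap L^1$, whose solution converges to branch $j$ and has type $N_{jl}$. For $(j,l)=(0,1)$ such data fill a nonempty open subset of $H^1\cap L^1$.*

**Remark 1.3.**

(A) The standing waves themselves have type 1. Thus the list in Theorem 1.1 is exactly the set of types which occur on branch $j$. For example, let $n=2$, $N_{01}=3$ and $N_{02}=N_{12}=2$.

- Ground states are approached at the rate $t^{-1/4}$, or $t^{-1/2}$, or $O(t^{-3/2})$.
- First excited states are approached at the rate $t^{-1/2}$ or $O(t^{-3/2})$.
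- Second excited states are always approached at the rate $O(t^{-3/2})$.

(B) If $n=1$ and $2E_1>E_0$, then (H2) is automatic, $\mathcal R=\{(-1,2)\}$ and $G_m=\lambda\psi_0\psi_1^2$. So (H3) is the condition of [SW2]. In general, (H1)–(H3) follow from the hypotheses of [CM2] for the cubic equation. We do not study the genericity of (H3).

(C) The $L^1$ norm of the data need not be small, and no regularity beyond $H^1$ is needed. For this reason we measure decay in $X$ rather than in $L^\infty$. By linear asymptotic completeness, $e^{-itH}\eta_+$ approaches a free wave in $L^2$.

**Relation to other work**

**A. Arbitrary small data.** Rates for all small localized data were obtained in [SW2] and by Tsai and Yau [TY2], for two bound states with $N_{01}=2$. The theorems of [CM1, CM2, CM3] allow any number of bound states and $H^1$ data, and they are qualitative. The question of rates under localization is explicitly left aside in [CM1].

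**B. Restricted classes of data.** For two bound states, Tsai and Yau constructed resonance dominated and radiation dominated solutions [TY1], and solutions converging to the excited state [TY3]. For more bound states and cubic resonances, Tsai [T] treated data whose ground state component is not too small. Nakanishi, Phan and Tsai [NPT] treated data near the first excited state, with the upper bound $t^{-1/2}$. Gang and Sigal [GS] obtained slower rates near a ground state whose neutral mode resonates at higher order.

For the Klein–Gordon equation with many bound states, Lei, Liu and Yang [LLY] proved decay at the slowest rate. They proved a matching lower bound when the slowest mode dominates initially.

We know of no earlier result for (1.1) which gives a rate for all small localized data when $n\ge2$ or $N_{01}\geq3$. Nor do we know of one which excludes intermediate rates or realizes the whole list.

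The mechanism of radiation damping goes back to [Si, BP, SW1], and the master equations to [SW2]. The first step in the construction of our profile is the refined profile of [CM2]. The modulation identity (4.3) is that of [CM3].

## 2. Structure of the proof

We write $u=\Psi(z)+\eta$, where $z\in\mathbb C^{n+1}$ and $\Psi$ is an approximately invariant family of multimode states. In Sections 3–6 we construct renormalized powers $J_l\approx|z_l|^2$ which obey the master equations
$$\frac{dJ_l}{dt}\approx-\sum_{m\in\mathcal R}m_l\,\Phi_m,\qquad \Phi_m=2\Gamma_m\prod_k|z_k|^{2|m_k|}.$$
The Lyapunov functions of [CM2, CM3] control one combination of the powers. A second normalization of the profile gives us an equation for each power separately.

Near branch $j$, the modes $l<j$ can only grow, so along a convergent solution they are negligible. A mode $l>j$ is damped at least by the term $J_l^{N_{jl}}$. Given $q$, call it *fast* if $N_{jl}<q$ and *slow* otherwise. A resonance involving a fast mode removes power from that mode, so its total effect is limited by the power which the fast modes carry. All other resonances have degree at least $q$ in the slow powers. Hence the slow powers either fall to the level of the fast ones, or decay no faster than $t^{-1/(q-1)}$.

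Section 7 proves this dichotomy in the presence of memory terms, and descends in $q$. Section 8 deduces Theorem 1.1. Section 9 combines the uniformity of the dichotomy with a degree argument to prove Theorem 1.2.

**Notation.** We put $\langle a,b\rangle=\operatorname{Re}\int a\bar b$ and $g(u)=\lambda|u|^2u$. Primes on maps of $z$ or $u$ denote real Fréchet derivatives. The spaces $L^2_s$ and $H^2_s$ carry the weight $\langle x\rangle^s$, with $s$ large and fixed.

Constants $c,C$ depend only on $V$ and $\lambda$. We fix $\epsilon>0$, small in terms of these constants, and choose $\epsilon_0$ so that $\sup_t\|u(t)\|_{H^1}\le\epsilon$. Unless stated otherwise, constants $K$ and those implied by $\lesssim$ may depend on $\epsilon$ and on the solution.

## 3. Nonlinear bound states and the multimode profile

For $z\in\mathbb C^{n+1}$ put $P=(P_l)=(|z_l|^2)$. Let $z^m=\prod z_l^{m_l}$, where a negative power $z_l^{-k}$ means $\bar z_l^{\,k}$. Set
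$$\Phi_m=2\Gamma_m|z^m|^2,\qquad\Phi=\sum_{m\in\mathcal R}\Phi_m,\qquad f=\Phi^{1/2}.$$
By (H3), $|z^m|\le Cf$ for every resonant $m$ when $|z|\le 1$. Each $m\in\mathcal R$ has $\|m\|\ge3$ and at least two nonzero entries. The indices supported on a pair $j<l$ are $e_j+N(e_l-e_j)$, $N\in\mathbb Z$. Therefore
$$m^{jl}:=e_j+N_{jl}(e_l-e_j)\in\mathcal R.\tag{3.1}$$
Let $\Theta_l=iz_le_l$ be the vector field which rotates $z_l$.

A *series* is a convergent power series in $(z,\bar z)$ with coefficients in a Banach space. The monomial $z^a\bar z^b$ has *index* $a-b$, and equals $z^{a-b}P^{\min(a,b)}$. Fix an integer $M>2\max N_{jl}+1$. We use three classes of series, defined by a condition on each of their monomials:

- $\mathcal I$: $a+b\ge|m|$ for some $m\in\mathcal R$;
- $\mathcal I'$: $a+b\ge|m|$ and $a+b\neq|m|$ for some $m\in\mathcal R$;
- $\mathcal K_M$: $a_l+b_l\ge M$ for two different values of $l$.

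These classes are preserved by conjugation, by multiplication by series, and by the $\Theta_l$. Differentiation maps $\mathcal K_M$ to $\mathcal K_{M-1}$. By (3.1), $\mathcal K_M\subset\mathcal I'$. Elements of $\mathcal I$, $\mathcal I'$ and $\mathcal K_{M-1}$ are $O(f)$, $O(|z|f)$ and $O(|z|f^2)$ respectively.

Fix $L>2(n+1)M+1$ with $L\ge\max_{\mathcal R}\|m\|$. If $m\in\mathcal M$ and $\|m\|>L$, then $m$ has an entry $\geq M$ and an entry $\le -M$, so $z^m\in\mathcal K_M$.

**Proposition 3.1.** *There are an $H^2_s$-valued series $\Psi(z)=\sum z_l\psi_l+O(|z|^3)$, with all indices in $\mathcal M$, and real analytic frequencies $\varpi_l(P)=E_l+O(|P|)$, with the following properties. Put*
$$W=-\sum_l\varpi_l\Theta_l,\qquad R=H\Psi+g(\Psi)-i\Psi'W,\qquad\Omega(\xi,\zeta)=\langle i\Psi'\xi,\Psi'\zeta\rangle .$$

*(i) $R-\sum_{m\in\mathcal R}z^m\Pi_cG_m\in\mathcal I'$, as an $L^2_s$-valued series.*

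*(ii) The one-form $\zeta\mapsto\langle R,\Psi'\zeta\rangle$ has coefficients in $\mathcal K_M$.*

*(iii) $\Psi(\rho e_j)=\Psi_{j,\rho}$ and $\varpi_j(\rho^2e_j)=E_{j,\rho}$.*

*(iv) There are analytic functions $J_l(P)=P_l(1+O(|P|))$ such that*
$$dJ_l(\xi)=2\Omega(\xi,\Theta_l)+O(f^2|z_l||\xi|).$$

The following lemma will be used twice.

**Lemma 3.2.** *Let $(A,\tilde g)$ be one of the following:*

- *$(H,g)$, acting on $H^2_s$;*
- *$A=\operatorname{diag}(E_l)$ on $\mathbb C^{n+1}$, with $\psi_l=e_l$, and a series $\tilde g=O(|z|^3)$ with real coefficients and indices in $\mathcal M$.*

*Let $\mathcal N\subset\mathcal M$ be finite and contain every $e_l$. Suppose that $\omega_m\notin\operatorname{spec}A$ for its other elements. Then there are real-valued analytic $\varphi_m(P)$ and $\varpi_l(P)$, with*
$$\varphi_{e_l}(0)=\psi_l,\qquad\langle\varphi_{e_l},\psi_l\rangle=1,\qquad\varpi_l(0)=E_l,$$
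*such that for $\varphi=\sum_{\mathcal N}z^m\varphi_m(P)$ and $W=-\sum\varpi_l\Theta_l$, the series $A\varphi+\tilde g(\varphi)-i\varphi'W$ has no index in $\mathcal N$.*

*Proof.* The part of index $m\in\mathcal N$ of this series is
$$z^m\big[(A-m\cdot\varpi)\varphi_m+\tilde g_m(P,(\varphi_a))\big],$$
where $\tilde g_m$ is real and analytic. At $P=0$, the function $\tilde g_m$ involves only those $\varphi_a$ with $\|a\|<\|m\|$, and it vanishes for $m=e_l$. So at $P=0$ the brackets can be made to vanish recursively.

The linearization at this solution is block triangular. For $m=e_l$, the diagonal block is $(\chi,\omega)\mapsto(A-E_l)\chi-\omega\psi_l$, where $\chi\perp\psi_l$. For the other $m$, it is $A-\omega_m$. All these blocks are invertible, from $H^2_s$ to $L^2_s$ in the first case. The analytic implicit function theorem completes the proof. ∎

*Proof of Proposition 3.1.*

**Step 1: the refined profile.** Apply Lemma 3.2 to $(H,g)$, with $\mathcal N=\{m\in\mathcal M:\omega_m<0,\ \|m\|\le L\}$. This is permitted by (H2). Call the result $\varphi,W^0$, and its residual $R^0$. Note that $\varphi_m(0)=\psi_m$.

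Every index of $R^0$ is resonant or has $\|m\|>L$. For $m\in\mathcal R$, the coefficient of $z^m$ is $G_m+O(|P|)$. Hence $R^0-\sum_{\mathcal R}z^mG_m\in\mathcal I'$.

**Step 2: removing the tangential part.** Define a vector field $Z$ by
$$\langle R^1,\varphi'\zeta\rangle=0\ \text{ for all }\zeta,\qquad R^1:=H\varphi+g(\varphi)-i\varphi'Z=R^0-i\varphi'(Z-W^0).$$
Since $\varphi'\zeta=\sum\zeta_l\psi_l+O(|z|^2|\zeta|)$, this determines $Z$ as a series. Moreover, $Z-W^0\in\mathcal I$ and $i\varphi'(Z-W^0)-\Pi_dR^0\in\mathcal I'$. Thus $R^1-\sum z^m\Pi_cG_m\in\mathcal I'$.

The symmetries $\varphi(e^{i\vartheta}z)=e^{i\vartheta}\varphi(z)$ and $\varphi(\bar z)=\overline{\varphi(z)}$ show that $iZ=\operatorname{diag}(E_l)z+\tilde g(z)$, with $\tilde g$ as in the second case of Lemma 3.2.

**Step 3: normalizing $Z$.** Apply that case with $\mathcal N=\{m\in\mathcal M:\|m\|\le L\}$. We obtain a map $\chi(z)=z+h(z)$ and a field $W$ such that $Z\circ\chi-\chi'W\in\mathcal K_M$. The component $h_k$ has no monomial of index $e_k$.

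We claim that $h\in\mathcal I$. Since $Z-W^0\in\mathcal I$, we have
$$(W-W^0)+h'W+i\operatorname{diag}(E_l)h+O(|z|^2)(h,\bar h)\in\mathcal I,$$
where the last term is a combination of the components of $h$ and $\bar h$ with $O(|z|^2)$ series as coefficients.

Suppose that $h$ has a monomial outside $\mathcal I$. Take one of least degree, say in component $k$ and of index $m\ne e_k$. The $k$th component of $W-W^0$ has only the index $e_k$. So the coefficient of our monomial, multiplied by $\omega_m-E_k$, must vanish. This contradicts (H2).

Put $\Psi=\varphi\circ\chi$. Then
$$R=R^1\circ\chi+i\varphi'(\chi)\,(Z\circ\chi-\chi'W).$$
The first term is orthogonal to the range of $\Psi'$. It differs from $R^1$ by an element of $\mathcal I'$, because $h\in\mathcal I$. The second term lies in $\mathcal K_M$. This proves (i) and (ii).

On a coordinate axis, $R$ and $h$ vanish. Thus $\Psi(\rho e_j)=\rho\varphi_{e_j}$ is the bifurcating bound state, which proves (iii).

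**Step 4: the powers.** The form $\Omega$ is closed, and $\Omega(W,\cdot)=d(\mathbf H\circ\Psi)-\langle R,\Psi'\cdot\rangle$. By (ii) and Cartan's formula, the Lie derivative $\mathcal L_W\Omega$ has coefficients in $\mathcal K_{M-1}$.

Decompose $\Omega=\sum_a\Omega_a$ under the rotations, so that $\mathcal L_{\Theta_l}\Omega_a=ia_l\Omega_a$. By gauge invariance, only $a$ with $\sum a_l=0$ occur. Since $W$ is rotation invariant, the $a$-component of $\mathcal L_W\Omega$ is
$$-i(a\cdot\varpi)\Omega_a-\sum_ld\varpi_l\wedge\iota_{\Theta_l}\Omega_a .$$
This is obtained from the coefficients of $\Omega_a$ by applying a matrix of series of the form $-i\omega_a+O(|z|^2)$. For $a\ne0$ that matrix is invertible, by (H2). Hence $\Omega-\Omega_0$ has coefficients in $\mathcal K_{M-1}$.

The average $\Omega_0$ is closed and rotation invariant. Therefore $2\Omega_0(\cdot,\Theta_l)=dJ_l$ for a rotation invariant series $J_l$ with $J_l(0)=0$. This series is a function of $P$, and its leading term is $P_l$. It vanishes on $\{z_l=0\}$, because $\Theta_l$ does. This proves (iv). ∎

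## 4. Decomposition and modulation equations

By the implicit function theorem, the conditions
$$u=\Psi(z)+\eta,\qquad\langle i\eta,\Psi'(z)\zeta\rangle=0\quad\text{for all }\zeta\in\mathbb C^{n+1}\tag{4.1}$$
define a smooth Lipschitz map $u\mapsto z$ on a small ball for the norm $\|\langle x\rangle^{-2}u\|_{H^{-1}}$. It sends $\Psi(z)$ to $z$. Along a solution, $z(t)$ is $C^1$ and $|z|+\|\eta\|_{H^1}\le C\epsilon$. Put
$$\nu(t)=\|\eta(t)\|_X,\qquad v=\dot z-W(z),\qquad Y=L^1\cap L^{4/3}.$$
Hölder's inequality and the embedding $H^1\subset L^2\cap L^4$ give
$$\Big|\int ab\Big|\le\|a\|_X\|b\|_Y,\qquad\|abc\|_Y\le C\|a\|_{H^1}\|b\|_{H^1}\|c\|_X.$$

**Proposition 4.1.** *We have $|v|\le C\epsilon^2(\nu+f)$ and*
$$\dot J_l=2\langle\eta,R'\Theta_l\rangle+O\big(|z_l|(\nu+f)^2\big).\tag{4.2}$$

*Proof.* Let $F=g(\Psi+\eta)-g(\Psi)-g'(\Psi)\eta$. Then
$$i\partial_t\eta+i\Psi'v=(H+g'(\Psi))\eta+F+R .$$
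We pair this with $\Psi'\zeta$ for a constant $\zeta$. Differentiating (4.1) in time gives
$$\langle i\partial_t\eta,\Psi'\zeta\rangle=-\langle i\eta,\Psi''(\dot z,\zeta)\rangle .$$
Differentiating the definition of $R$ gives
$$(H+g'(\Psi))\Psi'\zeta=i\Psi''(W,\zeta)+i\Psi'W'\zeta+R'\zeta .$$
The operator $H+g'(\Psi)$ is symmetric for $\langle\cdot,\cdot\rangle$. Using (4.1) once more, we obtain
$$\Omega(v,\zeta)=\langle i\eta,\Psi''(v,\zeta)\rangle+\langle\eta,R'\zeta\rangle+\langle F,\Psi'\zeta\rangle+\langle R,\Psi'\zeta\rangle.\tag{4.3}$$
The four terms on the right are bounded by $C|\zeta|$ times $\epsilon\nu|v|$, $\epsilon^2\nu$, $\epsilon\nu^2$ and $\epsilon f^2$ respectively. The last bound is Proposition 3.1(ii). Since $\Omega$ is nondegenerate, the estimate of $v$ follows.

The field $W$ preserves $P$, so $\dot J_l=dJ_l(v)$. Take $\zeta=\Theta_l(z(t))$ in (4.3) and use Proposition 3.1(iv) to obtain (4.2). ∎

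## 5. Estimation of the dispersion

We use two linear estimates, valid under (H1). The first is
$$\|e^{-itH}\Pi_c\|_{L^1\to L^\infty}\le C|t|^{-3/2};$$
see [JSS, GoS]. The second states that for fixed $\omega>0$ and $s$ large,
$$\|\langle x\rangle^{-s}e^{-itH}(H-\omega-i0)^{-1}\Pi_c\langle x\rangle^{-s}\|_{L^2\to L^2}\le C\langle t\rangle^{-3/2},\qquad t\ge0;\tag{5.1}$$
see [SW1, TY1] and [NPT, Section 2].

Interpolating the first estimate with unitarity gives
$$\|e^{-itH}\Pi_c\|_{Y\to X}\le C\kappa(|t|),\qquad\kappa(t)=\min(t^{-3/4},t^{-3/2}).$$
The kernel $\kappa$ is integrable. For convolution over $[0,t]$ we have $\kappa*\kappa\le C\kappa$ and $\kappa*\langle t\rangle^{-3/2}\le C\langle t\rangle^{-3/2}$. Put
$$A_0=\|\eta(0)\|_{H^1}+\|\eta(0)\|_{L^1}+f(0),\qquad\eta_c=\Pi_c\eta,$$
$$y_{mm'}(t)=\int G_{m'}\,e^{-itH}(H-\omega_m-i0)^{-1}\Pi_cG_m\,dx .$$

**Proposition 5.1.** *For $t\ge0$ and $m'\in\mathcal R$,*
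$$\nu\le CA_0\langle t\rangle^{-3/2}+C\kappa*f,\tag{5.2}$$
$$\Big|\int G_{m'}\eta_c\,dx+\sum_{m\in\mathcal R}y_{mm'}(0)z^m\Big|\le CA_0\langle t\rangle^{-3/2}+C\epsilon\,\kappa*f.\tag{5.3}$$
*If $f\in L^2(0,\infty)$, there is $\eta_+\in\Pi_cL^2$ such that*
$$\|\eta_c(t)-e^{-itH}\eta_+\|_2^2\le C\int_t^\infty(\nu+f)^2.\tag{5.4}$$

*Proof.* By (4.1), $\|\Pi_d\eta\|_{X}\le C\epsilon^2\nu$, so $\nu\le C\|\eta_c\|_X$. By Propositions 3.1(i) and 4.1,
$$i\partial_t\eta_c=H\eta_c+\sum_{m\in\mathcal R}z^m\Pi_cG_m+F_c,\qquad\|F_c\|_Y\le C\epsilon(\nu+f).$$
For the free term in Duhamel's formula we use $H^1\subset L^4$ when $t\le1$, and the $L^1$ bound when $t\geq1$. This gives
$$\nu\le CA_0\langle t\rangle^{-3/2}+C\kappa*(f+\epsilon\nu).$$
Since $\nu$ is bounded and $\kappa*\kappa\le C\kappa$, iteration gives (5.2).

Next, Proposition 4.1 yields
$$\tfrac{d}{dt}z^m=-i\omega_mz^m+\varrho_m,\qquad|\varrho_m|\le C\epsilon^2(\nu+f).\tag{5.5}$$
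Integrating $\frac d{dt'}[y_{mm'}(t-t')z^m(t')]$ over $[0,t]$, we find
$$-i\int_0^t\Big(\int G_{m'}e^{-i(t-t')H}\Pi_cG_m\,dx\Big)z^m(t')\,dt'=-y_{mm'}(0)z^m(t)+y_{mm'}(t)z^m(0)+y_{mm'}*\varrho_m .$$
By (5.1), $|y_{mm'}(t)|\le C\langle t\rangle^{-3/2}$. Together with Duhamel's formula and (5.2), this proves (5.3).

Finally, expanding the square of the norm gives
$$\Big\|\int_t^Te^{it'H}\Pi_cB(t')\,dt'\Big\|_2^2\le C\iint\kappa(|t'-t''|)\|B(t')\|_Y\|B(t'')\|_Y\le C\int_t^T\|B\|_Y^2 .$$
Applying this to the source term of the equation for $\eta_c$ proves (5.4). ∎

## 6. Normal form and master equations

Define
$$\mathcal E(t)=\epsilon\,\Phi+\epsilon\,(\kappa*f)^2+\epsilon^{-1}A_0^2\langle t\rangle^{-3}.$$

**Proposition 6.1 (Master equations).** *There are functions $\tilde J_l=J_l+O(\Phi)$ of $z$ such that, for $t\ge0$,*
$$\Big|\frac{d\tilde J_l}{dt}+\sum_{m\in\mathcal R}m_l\Phi_m\Big|\le C\mathcal E.\tag{6.1}$$

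*Proof.* By Proposition 3.1(i), $R'\Theta_l=\sum im_lz^m\Pi_cG_m+O(\epsilon f)$. So (4.2) becomes
$$\dot J_l=2\sum_{m'\in\mathcal R}m'_l\operatorname{Im}\Big(\overline{z^{m'}}\int G_{m'}\eta_c\,dx\Big)+O\big(\epsilon(\nu+f)^2\big).$$
Insert (5.3). By (5.2) and the Cauchy–Schwarz inequality, all errors are $O(\mathcal E)$. Since $\operatorname{Im}y_{mm}(0)=\Gamma_m$, the diagonal terms equal $-\sum m_l\Phi_m$.

For $m\ne m'$, we have $\omega_m\ne\omega_{m'}$ by (H2). By (5.5), $z^m\overline{z^{m'}}$ is then a constant multiple of its own time derivative, up to $O(\mathcal E)$. We absorb these derivatives into $\tilde J_l$. ∎

We need two bounds on the error. By Young's inequality,
$$\int_0^T\mathcal E\le C\epsilon\int_0^T\Phi+C\epsilon^{-1}A_0^2.\tag{6.2}$$
Next let $1\le t\le T\le\infty$ and $\frac12\le\theta<1$. Split $f$ at time $\theta t$. At times $t'\ge t$, the earlier part contributes at most $((1-\theta)t')^{-3/2}\int_0^tf$ to $\kappa*f$. Therefore
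$$\int_t^T\mathcal E\le C\epsilon\int_{\theta t}^T\Phi+K\mu_\theta(t),\qquad\mu_\theta(t):=\frac{(1+\int_0^tf)^2}{(1-\theta)^3\,t^2},\tag{6.3}$$
where $K$ depends only on $\epsilon$ and on an upper bound for $A_0$.

**Corollary 6.2.** *We have $\Phi\in L^1(0,\infty)$, and $P(t)\to\rho^2e_j$ for some $j$ and $\rho\ge0$.*

*Proof.* Sum (6.1) over $l$, and use $\sum m_l=1$ and (6.2). This gives $\Phi\in L^1$, and hence $\mathcal E\in L^1$. So each $\tilde J_l$ has a limit.

Since $\dot\Phi$ is bounded, $\Phi\to0$. Thus each $J_l$ has a limit, and so does $P$. By (3.1), at most one component of the limit is nonzero. ∎

Now fix $j$, and put
$$w=(z_l)_{l\ne j},\qquad\mathcal U=\{m\in\mathcal R:\ m_l=0\text{ for }l<j,\ \ m_l\ge0\text{ for }l>j\}.$$
Every $z^m$ with $m\in\mathcal R$ contains a factor from $w$, so $\Phi\le C\epsilon^4|w|^2$.

**Proposition 6.3 (Reduction near a branch).** *Suppose that $|w|\le\epsilon|z_j|$ on $[t,T]$, and that $z_l(T)=0$ for $l<j$. The case $T=\infty$, with $w(\infty)=0$, is allowed. Then*
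$$\sum_{l<j}J_l(t)+\sum_{m\notin\mathcal U}\int_t^T\Phi_m+\sum_{l>j}\Big|J_l(t)-J_l(T)-\sum_{m\in\mathcal U}m_l\int_t^T\Phi_m\Big|\le C\epsilon|w(T)|^2+C\int_t^T\mathcal E.\tag{6.4}$$

*Proof.* Integrating (6.1) gives $|w(t)|^2\le C|w(T)|^2+C\int_t^T(\Phi+\mathcal E)$. So the differences $\tilde J_l-J_l$ at times $t$ and $T$ are bounded by the right side of (6.4).

Suppose that $m\in\mathcal R$ and $m_l(E_l-E_j)<0$ for some $l$. Then $m'=m+m_l(e_j-e_l)$ has $\omega_{m'}>\omega_m$, so it is resonant. Hence
$$|z^m|\le(|z_l|/|z_j|)^{|m_l|}\,|z^{m'}|\le C\epsilon f ,$$
and $\Phi_m\le C\mathcal E$ for such $m$.

All remaining $m$ have $m_l\le0$ for $l<j$ and $m_l\ge0$ for $l>j$. For $l<j$, the integrated equation (6.1) therefore bounds $J_l(t)+\sum|m_l|\int_t^T\Phi_m$ by the right side of (6.4). This accounts for every $m\notin\mathcal U$. The equations with $l>j$ then give the last sum. ∎

## 7. Finite dimensional reduction and its time scales

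Keep $j$ fixed, and write $N_l=N_{jl}$. This sequence is nonincreasing in $l$. Put
$$\alpha_p=\frac1{p-1}\quad(p\ge2),\qquad\alpha_1=\frac32 .$$
If $m\in\mathcal U$ and $l>j$ is the largest index with $m_l>0$, then $0<\omega_m\le E_j+(E_l-E_j)\sum_{k>j}m_k$. Hence
$$\sum_{k>j}m_k\ge N_l.\tag{7.1}$$

In this section, $Q_l\ge0$ $(l>j)$ are arbitrary continuous functions on $[0,\infty)$, and $\Phi_m\ge0$ $(m\in\mathcal R)$ are arbitrary integrable functions. We define $\Phi$, $f$ and $\mu_\theta$ from them as before, and set
$$D_m(t)=\int_t^\infty\Phi_m,\qquad D=\sum_mD_m,\qquad S=\sum_{l>j}Q_l,\qquad Q^m=\prod_{l>j}Q_l^{m_l}.$$

**Proposition 7.1 (Quantization).** *There is $\delta>0$, depending only on the eigenvalues, with the following property. Let $K_0,t_0\ge1$ and $D(0)\le K_0$. Suppose that for all $t\ge t_0$ and $\theta\in[\frac12,1)$,*
$$K_0^{-1}Q^m\le\Phi_m\le K_0Q^m\qquad(m\in\mathcal U),\tag{7.2}$$
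$$\sum_{m\notin\mathcal U}D_m(t)+\sum_{l>j}\Big|Q_l(t)-\sum_{m\in\mathcal U}m_lD_m(t)\Big|\le\delta D(\theta t)+K_0\mu_\theta(t).\tag{7.3}$$
*Then there is a unique $p\in\{1\}\cup\{N_l\}$, the type of the system, such that*
$$D(t)+S(t)\le K_1t^{-\alpha_p}\quad(t\ge t_0),\qquad\text{and}\qquad\liminf_{t\to\infty}t^{\alpha_p}S(t)>0\ \text{ if }p\ge2 .$$
*The constant $K_1$ depends only on $K_0$, $t_0$ and the eigenvalues.*

*Proof.* In this proof, $C$ depends only on the eigenvalues. The other constants, and the times $t_1,t_2$, may depend also on $K_0$ and $t_0$. Additional dependence is shown by a subscript.

For $q\ge2$ put $\beta=\alpha_{q-1}$ and
$$\mathcal U_q=\{m\in\mathcal U:\ m_l=0\text{ whenever }N_l<q\},\qquad b_q=\sum_{m\in\mathcal U_q}D_m .$$

**Step 1: the fast modes.** If $q=2$, assume that $D\lesssim t^{-1}$. We claim that for $\tau\in[\frac14,1)$ and $t\ge2t_0$,
$$S(t)\le CD(\tau t)+K_\tau t^{-\beta},\qquad D(t)\le b_q(t)+C\delta D(\tau t)+K_\tau t^{-\beta}.\tag{7.4}$$

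Let $\theta=\sqrt\tau$. The Cauchy–Schwarz inequality gives $\mu_\theta\le K_\tau t^{-1}$. If $D\lesssim t^{-1}$, then a dyadic decomposition gives $\int_0^tf\lesssim\log(2+t)$, so $\mu_\theta\le K_\tau t^{-3/2}$. In all cases $\mu_\theta\le K_\tau t^{-\beta}$. The first inequality in (7.4) now follows from (7.3).

Let $N_l<q$. By (7.2) for $m^{jl}$, we have $\int_{\theta t}^tQ_l^{N_l}\le K_0D(\theta t)$. So at some time $t'\in[\theta t,t]$, Young's inequality gives
$$Q_l(t')\le\Big(\frac{K_0D(\theta t)}{(1-\theta)t}\Big)^{1/N_l}\le\delta D(\theta t)+K_\tau t^{-1/(N_l-1)} .$$
Here $1/(N_l-1)\ge\beta$. Apply (7.3) at time $t'$, and use that each $D_m$ is nonincreasing:
$$\sum_{m\in\mathcal U}m_lD_m(t)\le2\delta D(\tau t)+K_\tau t^{-\beta}.$$
Sum over these $l$, and add the bound (7.3) for $m\notin\mathcal U$. This proves (7.4).

**Step 2: a first rate.** Take $q\ge3$ larger than all the $N_l$, so that $b_q=0$. Then (7.4) reads $D(t)\le C\delta D(t/4)+Kt^{-\beta}$. For small $\delta$, iteration gives $D\lesssim t^{-\alpha_{q-1}}$.

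We now descend in $q$. Suppose that $q\geq2$ and $D\lesssim t^{-\alpha_q}$. We show that either $D\lesssim t^{-\beta}$, or the system has type $q$. This will prove the proposition, since the bound on $S$ follows from (7.4).

**Step 3: removing the delay.** By (7.4) with $\tau=\frac14$, we have $S\lesssim t^{-\alpha_q}$. By (7.1) and (7.2),
$$-b_q'\lesssim S^q\le K't^{-1}S .$$
Fix $\tau$ so close to $1$ that $K'\log(1/\tau)\lesssim\delta$ with a small enough implied constant, and $\tau^\beta\ge\frac{15}{16}$. Integrating over $[t,t/\tau]$ and using (7.4), we then obtain
$$b_q(t)\le b_q(t/\tau)+C\delta D(\tau t)+Kt^{-\beta}.$$
Since $b_q\le D$, the second part of (7.4) gives, for small $\delta$,
$$D(t)\le D(t/\tau)+\tfrac18D(\tau t)+K''t^{-\beta}.$$
Thus $\hat D=D+16K''t^{-\beta}$ satisfies
$$\hat D(t)\le\hat D(t/\tau)+\tfrac18\hat D(\tau t).$$

Consequently, if the inequality
$$\hat D(\tau t)\le2\hat D(t)\tag{7.5}$$
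holds at time $t$, it also holds at time $t/\tau$. Consider a sequence $t\tau^{-i}$, $i=0,1,\dots$, starting in $[2t_0,2t_0/\tau]$. At each failure of (7.5), $\hat D$ is halved. Its lower bound $16K''t^{-\beta}$ is only multiplied by $\tau^\beta>\frac12$. So the number of failures is bounded, and (7.5) holds for all $t\ge t_1$.

Insert (7.5) into (7.4) and (7.3). For $t\ge t_1$ this gives
$$D\le2b_q+Kt^{-\beta},\qquad\tfrac12b_q-Kt^{-\beta}\le S\lesssim b_q+t^{-\beta},\qquad-b_q'\lesssim(b_q+t^{-\beta})^q.\tag{7.6}$$

**Step 4: the dichotomy.** Wherever $t\ge t_1$ and $b_q\ge t^{-\beta}$, (7.6) gives $(b_q^{1-q})'\le K_2$. Since $\beta(q-1)>1$, we can choose $t_2\ge t_1$ such that $K_2t\le\frac12t^{\beta(q-1)}$ for $t\ge t_2$.

If $b_q\le2t^{-\beta}$ for all $t\ge t_2$, then $D\lesssim t^{-\beta}$ by (7.6). This is the first alternative.

Otherwise, $b_q(t_3)>2t_3^{-\beta}$ for some $t_3\ge t_2$. As long as $b_q\ge t^{-\beta}$ continues to hold,
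$$b_q(t)^{1-q}<\tfrac12t_3^{\beta(q-1)}+K_2t\le t^{\beta(q-1)}.$$
By continuity, this holds for all $t\ge t_3$. Hence $\liminf t^{\alpha_q}b_q>0$, and by (7.6), $\liminf t^{\alpha_q}S>0$.

It remains to see that $q$ is one of the $N_l$. If it were not, (7.1) would give $-b_q'\lesssim S^{q+1}$. Then $b_q\lesssim t^{-2\alpha_q}$, a contradiction. ∎

The constant $K_1$ is uniform because $t_3$ enters only the lower bound. From now on $\epsilon$ is so small that the terms $C\epsilon$ arising from (6.3) and (6.4) are at most $\delta$.

## 8. Rates of relaxation: proof of Theorem 1.1

Let $j$ and $\rho$ be given by Corollary 6.2, and let $D(t)=\int_t^\infty\Phi$.

### 8.1 The case $\rho>0$

Choose $t_0\geq1$ such that $|w|\le\epsilon|z_j|$ and $\rho/2\le|z_j|\le2\rho$ for $t\ge t_0$. Then $Q_l=J_l$ satisfies (7.2). It satisfies (7.3) by (6.3) and (6.4) with $T=\infty$. Let $p$ be the type given by Proposition 7.1.

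We have $\mu_{1/2}\lesssim t^{-\alpha_p}$. Hence (6.4), (6.1) for $l=j$, and (5.2) give
$$|w|^2+|P_j-\rho^2|+\int_t^\infty(\nu+f)^2\lesssim t^{-\alpha_p},\qquad f+\nu\lesssim t^{-\alpha_p/2}.\tag{8.1}$$
Write $z_j=|z_j|e^{-i\gamma}$. By Propositions 3.1(iii) and 4.1,
$$\|\Psi(z)-e^{-i\gamma}\Psi_{j,\rho}\|_{H^2_s}\lesssim|w|+|P_j-\rho^2|,\qquad|\dot\gamma-E_{j,\rho}|\lesssim|w|^2+|P_j-\rho^2|+\nu+f.\tag{8.2}$$

**Type $p\ge2$.** The upper bounds in part (1) follow from (8.1), (8.2) and (5.4).

For the phase, (8.1) gives $\int_T^{2T}(\nu+f)\lesssim T^{(1-\alpha_p)/2}\le T^{1-\alpha_p}$. We sum this over dyadic $T$.

For the lower bound, the map $u\mapsto z$ is Lipschitz and sends $e^{i\vartheta}\Psi_{j,\rho}$ to $e^{i\vartheta}\rho e_j$. Therefore, for every $\vartheta$,
$$t^{-\alpha_p/2}\lesssim S^{1/2}\le C|w|\le C\|\langle x\rangle^{-2}(u-e^{i\vartheta}\Psi_{j,\rho})\|_2 .$$

**Type $p=1$.** We improve (8.1) in three stages.

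*First stage.* Since $D\lesssim t^{-3/2}$, we have $f\in L^1$ and $\mu_{1/2}\lesssim t^{-2}$. For $m\in\mathcal U$ we have $\Phi_m\lesssim S^2\lesssim t^{-3}$. So (7.3) gives $D(t)\le\delta D(t/2)+Kt^{-2}$, whence $D\lesssim t^{-2}$. As in (8.1),
$$|w|^2+|P_j-\rho^2|+\int_t^\infty(\nu+f)^2\lesssim t^{-2}.\tag{8.3}$$

*Second stage: the unstable modes.* Let $\mathcal V=\{l:E_l<2E_j\}$. The only $z^m$, $m\in\mathcal R$, of degree one in $w$ are $z_j^2\bar z_l$ with $l\in\mathcal V$. Let $\Phi_*$ be the sum of the corresponding $\Phi_m$. By (8.3), $\Phi=\Phi_*+O(t^{-4})$.

Put $U=\sum_{l\in\mathcal V}\tilde J_l$. Then
$$c\Phi_*-Kt^{-4}\le\rho^4U\le C\Phi_*+Kt^{-4}.$$
For $0<a\le1$ let
$$B=\sup_{t\geq0}\frac{\Phi(t)}{\langle t\rangle^{-3}+a}<\infty .$$
Then $(\kappa*f)^2\le CB(\langle t\rangle^{-3}+a)$, and (6.1) gives
$$\dot U\ge c\rho^4U-C\epsilon B(\langle t\rangle^{-3}+a)-Kt^{-3}\qquad(t\ge t_0).$$
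Since $U$ is bounded, we may integrate from $t$ to $\infty$ against $e^{-c\rho^4t'}$. This yields
$$\rho^4U(t)\le C\epsilon B(\langle t\rangle^{-3}+a)+Kt^{-3}.$$
Hence $B\le C\epsilon B+K$, with $K$ independent of $a$. Letting $a\to0$, we obtain $f\lesssim t^{-3/2}$. Therefore $\nu\lesssim t^{-3/2}$, and $|z_l|\lesssim t^{-3/2}$ for $l\in\mathcal V$.

*Third stage: the other modes.* Let $l\notin\mathcal V\cup\{j\}$. Each monomial of $R'\Theta_l$ lies in $\mathcal I$ and contains $z_l$ or $\bar z_l$. It therefore has degree at least two in $w$, and $\|R'\Theta_l\|_Y\lesssim|z_l||w|$. By (4.2) and (8.3),
$$|\dot J_l|\lesssim J_l^{1/2}\,t^{-5/2}.$$
Since $J_l\to0$, this gives $|z_l|\lesssim t^{-3/2}$.

Part (2) now follows from (8.2), (8.3) and (5.4).

### 8.2 The case $\rho=0$

The function $\Lambda=\sum|E_l|\tilde J_l$ is comparable to $|z|^2$. By (6.1), $\dot\Lambda=\sum\omega_m\Phi_m+O(\mathcal E)$. Integrating from $t$ to $\infty$ and using (6.3), we get
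$$|z(t)|^2+D(t)\le C\epsilon D(t/2)+K\mu_{1/2}(t).$$
Estimating $\mu_{1/2}$ as before, we obtain successively $D\lesssim t^{-1}$, $D\lesssim t^{-3/2}$ and $|z|^2+D\lesssim t^{-2}$. Hence $f\lesssim t^{-3}$ and $\nu\lesssim t^{-3/2}$.

Since $\|R'\Theta_l\|_Y\le C|z_l||z|^2$, (4.2) gives $|\dot J_l|\lesssim J_l^{1/2}t^{-3}$. So $|z|\lesssim t^{-2}$. Together with (5.4), this proves part (2), with $\gamma=E_jt$. ∎

## 9. Realization of the rates: proof of Theorem 1.2

Fix $j<n$ and $p\in\{N_{jl}:l>j\}$. Let $k$ be the largest index with $N_{jk}=p$, and put $I=\{0,\dots,k\}\setminus\{j\}$. Fix a small $\rho>0$. For small $\sigma>0$ consider the sphere
$$\Sigma=\{z:\ z_j=\rho,\ \ z_l=0\text{ for }l>k,\ \ |(z_l)_{l\in I}|=\sigma\}.$$
We use data with
$$\operatorname{dist}(z(0),\Sigma)+\|\eta(0)\|_{H^1}+\|\eta(0)\|_{L^1}\le\epsilon\sigma.\tag{9.1}$$
For these data $A_0\le C\epsilon\sigma$. In this section, constants $K$ may depend on $\rho$ and $\epsilon$, but not on $\sigma$, $T$ or the data.

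Call a finite $T\geq0$ *admissible* if $z_l(T)=0$ for all $l<j$. Call $T=\infty$ admissible if $w\to0$.

**Step 1: a priori bounds.** Let $T$ be admissible, and put $\Lambda=\sum(E_l-E_j)\tilde J_l$. By (6.1),
$$\dot\Lambda\le-|E_j|\Phi+C\mathcal E .$$
Also $\Lambda(0)\le C\sigma^2$, and $\Lambda(T)\ge c|w(T)|^2-C\Phi(T)\ge0$. With (6.2), this gives
$$\int_0^T\Phi\le C\sigma^2,\qquad\int_0^T\mathcal E\le C\epsilon\sigma^2.\tag{9.2}$$
By (6.1) again, $|w|\le C\sigma$ and $|P_j-P_j(0)|\le C\sigma^2$ on $[0,T]$. For small $\sigma$, therefore, $|w|\le\epsilon|z_j|$ and $\rho/2\le|z_j|\le2\rho$ on $[0,T]$.

**Step 2: an auxiliary system.** On $[0,T]$ take $Q_l=J_l$ for $l>j$, and the $\Phi_m$ of the solution. If $T<\infty$, continue these functions for $t>T$ by the model equations
$$\dot Q_l=-\sum_{m\in\mathcal U}m_l\Phi_m,\qquad\Phi_m=Q^m\ \ (m\in\mathcal U),\qquad\Phi_m=0\ \ (m\notin\mathcal U).$$
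For $t>T$, vanishing components remain zero, and $\dot Q_l\le-Q_l^{N_l}$. So $Q_l=O(t^{-1/(N_l-1)})$, and the left side of (7.3) vanishes for $t\geq T$. In particular, $|w(T)|^2\le CD(T)$.

By (6.3) and (6.4), the continued system satisfies the hypotheses of Proposition 7.1, with $t_0=1$ and with $K_0$ independent of $\sigma$, $T$ and the data. It therefore has a type. The decay of the model equations shows that, for finite $T$,
$$\text{type}\le\max\big(\{1\}\cup\{N_l:\ l>j,\ z_l(T)\neq0\}\big).\tag{9.3}$$

**Step 3: for small $\sigma$, the type is at least $p$.** Apply (6.4) at $t=0$. By (9.2), its right side is at most $C\epsilon\sigma^2$. So the modes $l<j$ carry initial power at most $C\epsilon\sigma^2$. By (9.1), the same is true of the modes $l>k$, which are those with $N_l<p$.

It follows that $D_m(0)\le C\epsilon\sigma^2$ for $m\notin\mathcal U_p$, whereas $S(0)\ge c\sigma^2$. Hence $b_p(0)\ge c\sigma^2$.

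Since $S\le C\sigma^2$ at all times, (7.1) gives $-b_p'\le K\sigma^{2p}$. Thus
$$D(t_*)\ge\tfrac12c\sigma^2\qquad\text{at }\ t_*=\frac{c}{2K}\,\sigma^{-2(p-1)}.$$
If the type were smaller than $p$, the uniform bound of Proposition 7.1 would give
$$D(t_*)\le K_1t_*^{-\alpha_{p-1}}\le K\sigma^{2(p-1)\alpha_{p-1}}.$$
Since $(p-1)\alpha_{p-1}>1$, this is impossible for small $\sigma$. We now fix such a $\sigma$.

**Step 4: a degree argument.** Take $u(0)=\Psi(z)$ with $z\in\Sigma$, and consider the maps
$$\mathcal F_T:\Sigma\to\mathbb C^I,\qquad z\mapsto(z_l(T))_{l\in I}.$$
They depend continuously on $T$, and $\mathcal F_0$ is the standard inclusion of the sphere.

No $\mathcal F_T$ has a zero. Indeed, at a zero $T$ would be admissible, and (9.3) would give a type smaller than $p$, contrary to Step 3. Hence $\mathcal F_T/|\mathcal F_T|$ has degree one and is onto.

So for each $T$ there is a datum with $z_l(T)=0$ for all $l\in I\setminus\{k\}$. For this datum $T$ is admissible, and by (9.3) and Step 3 the type is exactly $p$. Proposition 7.1 gives
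$$\sum_{l>j}J_l(t)\le K_1t^{-\alpha_p}\qquad(1\le t\le T),$$
with $K_1$ independent of $T$.

Let $T\to\infty$ along a sequence for which the data converge in the compact set $\Sigma$. By continuous dependence on the data, the limiting solution satisfies the same bound for all $t\ge1$. It also satisfies $|z_j|\ge\rho/2$ for all $t\geq 0$. It therefore converges to branch $j$, with type at most $p$. Step 3 with $T=\infty$ shows that its type equals $p$. These data tend to zero in $H^1\cap L^1$ with $\rho$ and $\sigma$.

Finally, let $j=0$ and $p=N_{01}$. Then every finite $T$ is admissible. By Step 1, every solution with (9.1) converges to a nonzero ground state. By Step 3 with $T=\infty$, its type is at least $N_{01}$, which is the largest possible value. The data (9.1) contain a neighborhood of $\Psi(\Sigma)$ in $H^1\cap L^1$. ∎
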